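\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newcommand{\col}{\mathrm{col}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\eps}{\varepsilon}

\title{Counting Cliques and Cycles in Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Counting copies of a fixed graph is known to be as hard in dense random graphs as in the worst case. Much less is known for the sparse random graph $G(n,n^{-\alpha})$. There the reduction of Boix-Adser\`a, Brennan and Bresler loses a factor $n^{\alpha}$ for every edge of the pattern, and it tolerates only polynomially small error. They asked for a better lower bound for cliques, and for a reduction which tolerates more error.

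We give a reduction which does both, and which also applies to sparse patterns. For every $0<\alpha<1$ we show:
\begin{itemize}
\item The exponent of counting $k$-cliques in $G(n,n^{-\alpha})$, even with a small constant error, is essentially at least $1-\alpha(k-1)/2$ times the worst-case exponent of detecting them. This factor is positive all the way to the threshold at which $k$-cliques disappear. The same holds for every pattern, with its own threshold.
\item Counting $k$-cycles, $k$-paths or $k$-matchings in $G(n,n^{-\alpha})$ is \emph{equivalent}, up to a constant factor in the exponent, to counting patterns with $\Theta((1-\alpha)k)$ edges in the worst case.
\end{itemize}
Both statements are unconditional reductions. We also classify the hereditary families of patterns which are tractable on sparse random graphs, and show that under the $k$-Cycle Hypothesis, counting long closed walks in these graphs requires nearly quadratic time.
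\end{abstract}

\section{Introduction}

The worst-case complexity of counting copies of a fixed graph $H$ has been studied in great detail \cite{CDM,CM,FG}. The hard instances in this theory are carefully constructed, so one would like to know whether typical inputs are hard as well. We consider this question for the Erd\H{o}s--R\'enyi graph $G(n,p)$ with $p=n^{-\alpha}$, where $0<\alpha<1$ is fixed. Its average degree is about $n^{1-\alpha}$, which may be an arbitrarily small power of $n$.

\subsection{Counting Cliques on Average}

Following \cite{BRSV}, Goldreich and Rothblum \cite{GR} constructed a distribution of graphs on which counting $k$-cliques is as hard as in the worst case. Boix-Adser\`a, Brennan and Bresler \cite{BBB} obtained such a reduction for $G(n,p)$ itself. It slows the algorithm down by a factor
$\Upsilon=p^{-\binom k2}(\log n)^{O(1)}$,
and it requires the algorithm to err with probability less than $1/\Upsilon$. For constant $p$ this is essentially lossless. For $p=n^{-\alpha}$ it subtracts $\alpha\binom k2$ from the exponent.

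When \cite{BBB} was written, the best worst-case exponent for detecting or counting $k$-cliques was about $\omega k/3$ \cite{NP}, where $\omega$ is the matrix multiplication exponent. Taking this to be optimal, it was concluded in \cite{BBB} that the average-case exponent has the form
\begin{equation}\label{eq:BBB}
\frac{\omega k}{3}-C\alpha\binom k2\qquad\text{with}\qquad \frac{\omega}{9}\le C\le 1,
\end{equation}
up to lower-order terms. Two of the open problems posed there are to prove a lower bound with a better constant $C$, and to tolerate algorithms with larger error. Note that with $C=1$ the lower bound becomes vacuous at densities where the graph still contains $n^{\Omega(k)}$ cliques of size $k$.

\subsection{Counting Cycles on Average}

For sparse patterns the gap is wider. Counting $k$-cycles or $k$-paths is $\#W[1]$-hard \cite{FG}, and so is counting the patterns of any (recursively enumerable) family with unbounded vertex-cover number \cite{CM}. On the other hand, every pattern with $k$ edges can be counted in time $n^{0.174k+o(k)}$ \cite{CDM}. A reduction which pays $1/p$ per edge therefore says nothing about long cycles once $\alpha>0.174$. To our knowledge, it was not known whether the exponent of counting $k$-cycles in $G(n,n^{-1/2})$, say, has to grow with $k$.

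\subsection{Our Results}

Several standard hypotheses, among them the Exponential Time Hypothesis and the optimality of the exponent $\omega k/3$, were refuted in 2026; see \cite{Fischer,Rect} and the references there. We therefore state our results as reductions, which are valid whatever the worst-case exponents turn out to be.

We reduce from the usual partite version of the subgraph problem. Let $F$ be a loopless multigraph. An \emph{$F$-host} $B$ consists of disjoint sets $B_i$ for $i\in V(F)$, called \emph{classes}, and a relation $B_e\subseteq B_i\times B_j$ for each edge $e=ij$. We let $\col(F,B)$ be the number of tuples $(x_i)\in\prod_iB_i$ with $(x_i,x_j)\in B_e$ for every edge $e=ij$. The problem $\textsc{count}_F$ is to compute $\col(F,B)$, and $\textsc{detect}_F$ is to decide whether it is positive. We write $M$ for the size of the largest class.

The \emph{error} of an algorithm on $G(n,p)$ is the probability of a wrong answer, over both the input and the algorithm's coins. We call the error \emph{small} if it is $(\log n)^{-\omega(1)}$. Let $\rho(H)$ be the maximum of $e(K)/v(K)$ over the subgraphs $K$ of $H$. With high probability, $G(n,n^{-\alpha})$ contains a copy of $H$ if $\alpha\rho(H)<1$, and contains none if $\alpha\rho(H)>1$. Our first theorem covers the whole of the former range. Here and below, $\eps_H>0$ is a constant depending only on $H$.

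\begin{theorem}\label{thm:general}
Let $H$ be a graph without isolated vertices, let $0<\gamma<1-\alpha\rho(H)$ and let $c\ge2$. If the copies of $H$ in $G(n,n^{-\alpha})$ can be counted in time $O(n^c)$ with error at most $\eps_H$, then $\textsc{detect}_H$ can be solved in worst-case time $\tilde O(M^{c/\gamma})$.
\end{theorem}

Since $\rho(K_k)=(k-1)/2$, we obtain the following answer to the two problems of \cite{BBB}.

\begin{corollary}\label{cor:clique}
Let $w_k$ be the worst-case exponent of randomized $k$-clique detection, and let $\alpha<2/(k-1)$ and $c\ge2$. If the $k$-cliques of $G(n,n^{-\alpha})$ can be counted in time $O(n^c)$ with error at most $\eps_{K_k}$, then
$$c\;\ge\; w_k-\frac{w_k}{k}\cdot\alpha\binom k2 .$$
\end{corollary}

Thus the constant $C=1$ is replaced by $w_k/k\le\omega/3+O(1/k)$, and the permitted error rises from about $n^{-\alpha\binom k2}$ to a constant. Unlike \cite{BBB}, we start from worst-case detection rather than counting. We do not determine the best possible value of $C$.

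For cycles, paths and matchings we prove reductions in both directions.

\begin{theorem}\label{thm:cycles}
Let $H$ be the cycle, the path or the matching with $k$ edges. Put $t=(1-\alpha)k$ and let $c\ge3$.\\
(i) Suppose that the copies of $H$ in $G(n,n^{-\alpha})$ can be counted in time $O(n^c)$ with small error. Then for every $F$ with at most $t/20$ edges, $\textsc{count}_F$ can be solved in worst-case time $\tilde O(M^{3c})$. If the error is only assumed to be at most $\eps_H$, the same holds for $\textsc{detect}_F$.\\
(ii) Conversely, suppose that for every $F$ with at most $3t$ edges, $\textsc{count}_F$ can be solved in worst-case time $O(M^c)$. Then the copies of $H$ in $G(n,n^{-\alpha})$ can be counted in time $\tilde O(n^c)$ with error $n^{-\Omega(1)}$.
\end{theorem}

So, up to absolute constants, passing from worst-case inputs to $G(n,n^{-\alpha})$ has just one effect: it multiplies the parameter by $1-\alpha$. This leads to a dichotomy. Call a family of graphs $\mathcal H$ \emph{$\alpha$-tractable} if there is a $c$ such that for every $H\in\mathcal H$, the copies of $H$ in $G(n,n^{-\alpha})$ can be counted in time $O(n^c)$ with small error.

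\begin{corollary}\label{cor:dichotomy}
Let $\mathcal H$ be closed under induced subgraphs. If some matching does not belong to $\mathcal H$, then $\mathcal H$ is $\alpha$-tractable. Otherwise, $\mathcal H$ is $\alpha$-tractable if and only if there is a $c'$ such that for every $k$, the $k$-cliques of an arbitrary graph can be counted in randomized time $O(n^{c'})$.
\end{corollary}

The last condition is the randomized, non-uniform form of $FPT=\#W[1]$.

Our final result concerns closed walks of a fixed length. In a graph with $m$ edges these can be counted in time $O(nm)$, or in time $n^{\omega+o(1)}$, so here we cannot afford to lose a constant factor in the exponent.

\begin{theorem}\label{thm:walks}
Let $c>\max\{3/2,\,2-\alpha\}$. Suppose that for infinitely many $k$, the closed $k$-walks of $G(n,n^{-\alpha})$ can be counted in time $O(n^c)$ with small error. Then for all $\ell\ge3$ and $\eps>0$, one can count the closed $\ell$-walks, and detect a directed $\ell$-cycle, in an arbitrary digraph with $m$ edges in time $O(m^{c+\eps})$.
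\end{theorem}

The $k$-Cycle Hypothesis \cite{AHRVW,LVW} asserts that no exponent below $2$ suffices for detecting directed cycles of all fixed lengths, in terms of $m$. If it holds for randomized algorithms, then for all $\alpha$ and $\eps$ and all large $k$, the closed $k$-walks of $G(n,n^{-\alpha})$ cannot be counted in time $O(n^{2-\eps})$ with small error. This matches the bound $O(nm)$ as $\alpha\to1$, and it is tight for every $\alpha$ if $\omega=2$.

The proofs share the following scheme. In \cite{BBB}, a given worst-case graph is written as a combination of sparse random graphs, and about $1/p$ of these are needed merely to cover its edges. We reverse the order. We first sample a random graph $\Gamma$ of density $2p$, and only then choose the hard instance, as a subgraph $W$ of $\Gamma$. A uniformly random subgraph of $\Gamma$ has density $p$. Hence a random self-reduction carried out \emph{inside} $\Gamma$ evaluates the count on $W$ with very few queries, however $W$ depends on $\Gamma$. What remains is to find a subgraph of $\Gamma$ which encodes a given host, and we do this in three different ways.

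\subsection{Related Work}

For constant $p$, the results of \cite{BBB} were extended to other patterns in \cite{DLV,FLR,HS}, and Goldreich \cite{Goldreich} gave a short reduction for the parity of the number of cliques when $p=1/2$. The algebra in Lemma~\ref{lem:self} is taken from this line of work: binary expansions appear in \cite{BBB,GR17}, and inclusion-exclusion over classes of edges in \cite{DLV}. Lemma~\ref{lem:extract} uses the expansion of subgraph counts into homomorphism counts \cite{CDM,Lovasz}. The usual way of isolating one term of this expansion takes tensor products, which do not preserve randomness. We work instead with edge-injective homomorphisms, which were studied in \cite{CDR}.

Subdivisions have been used before to transfer hardness to sparse graphs. Dreier and Rossmanith \cite{DR} proved that first-order model checking is hard on sparse random graphs whose vertices are labelled by an adversary. Bressan, Goldberg, Meeks and Roth \cite{BGMR} proved worst-case hardness of counting in monotone somewhere dense classes. In both settings an adversary selects a part of the graph, whereas our inputs are plain random graphs. Gishboliner, Levanzov, Shapira and Yuster \cite{GLSY} reduced directed-cycle detection to counting closed walks in subdivided graphs, and replaced subdivided edges by walk counts; we use both steps. Disjoint paths in random graphs were constructed in \cite{BFSU}. We need a layered version with a subquadratic running time, which we prove directly.

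Our method gives nothing at the threshold $\alpha\rho(H)=1$, where lower bounds are known in restricted models of computation \cite{Rossman}. We also leave open the classification of families which are not closed under induced subgraphs.

\paragraph{Paper Overview:}
Section~\ref{sec:prelim} fixes our conventions, and Section~\ref{sec:self} contains the self-reduction. Theorem~\ref{thm:general} is proved in Section~\ref{sec:labels}, Theorem~\ref{thm:cycles} and Corollary~\ref{cor:dichotomy} in Section~\ref{sec:trees}, and Theorem~\ref{thm:walks} in Section~\ref{sec:routing}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $p=n^{-\alpha}$ and $n$ is large. Implicit constants may depend on $\alpha$ and on the patterns. Except in Corollary~\ref{cor:dichotomy}, patterns have no isolated vertices; an isolated vertex of $F$ only multiplies $\col(F,B)$ by the size of its class.

All algorithms are randomized, and a worst-case algorithm may err with probability $1/3$. Graphs are given by sorted adjacency lists, and we ignore the negligible imprecision in sampling with real probabilities. With high probability a random graph of density $O(p)$ can be sampled in time $\tilde O(n^{2-\alpha})$. A reduction which exceeds its time bound is stopped, adding $o(1)$ to its error.

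We write $\hom(H,G)$ and $\inj(H,G)$ for the numbers of homomorphisms and of injective homomorphisms from $H$ to $G$. The latter is $|\mathrm{Aut}(H)|$ times the number of copies of $H$. If $\pi$ is a partition of $V(H)$ into independent sets, the \emph{quotient} $H/\pi$ is the simple graph obtained by identifying the vertices in each block.

\begin{definition}
A simple graph $J$ is a \emph{folding} of $H$ if there is a homomorphism from $H$ to $J$ which maps $E(H)$ bijectively onto $E(J)$.
\end{definition}

Every graph is a folding of itself. By following an Euler tour, we see that a connected graph with $k$ edges and even degrees is a folding of the cycle, the path and the matching with $k$ edges.

\begin{definition}
The \emph{random host} $\Gamma_J(N,q)$ is the $J$-host with classes $V_i$ of size $N$ in which, for every edge $e=ij$, each pair in $V_i\times V_j$ belongs to $\Gamma_e$ with probability $q$, all independently. A \emph{subhost} $W$ of $\Gamma$ has the same classes and satisfies $W_e\subseteq\Gamma_e$ for all $e$.
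\end{definition}

We will use the following standard second moment estimate (see \cite{JLR}). Its proof is in the appendix.

\begin{lemma}\label{lem:moment}
Let $R$ be an independent set, possibly empty, in a graph $J$. Consider a $J$-host whose classes have size $1$ at the vertices of $R$ and size $N'$ elsewhere, and in which each pair is present independently with probability $q$. Let $X$ be its value of $\col(J,\cdot)$. For $K\subseteq E(J)$, let $u(K)$ be the number of vertices outside $R$ incident with $K$. Then
$$\Pr[X<\mathbb EX/2]=O(1/\Lambda),\qquad\text{where}\qquad \Lambda=\min_{\emptyset\ne K\subseteq E(J)}(N')^{u(K)}q^{|K|}.$$
\end{lemma}

\section{From Random Graphs to Their Subgraphs}\label{sec:self}

In this section we show that an algorithm for $G(n,p)$ can be used to count in an \emph{arbitrary} subhost of a random host. We identify a set of pairs from $[n]$ with its indicator vector.

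Let $f$ be a multilinear integer polynomial of degree at most $k$ in the edge variables of a graph on $[n]$, and let $P_1,\dots,P_k$ be disjoint sets of pairs. Denote by $f^*$ the sum of those terms of $f$ which contain a variable from every $P_i$. Such a term contains exactly one variable from each $P_i$, and no others. Therefore $f^*(Z_1,\dots,Z_k)$ is linear in each of its arguments $Z_i\in\mathbb Z^{P_i}$.

\begin{lemma}\label{lem:self}
Let $\Gamma_i\subseteq P_i$ contain each pair with probability $2p$, all independently. Let $W_i\subseteq\Gamma_i$ be chosen in any way, possibly at random and depending on $\Gamma_1,\dots,\Gamma_k$. Then for every $s\ge1$, one can compute $f^*(W_1,\dots,W_k)$ modulo $2^s$ from the values of $f$ on $(2s)^k$ graphs, each of which is distributed exactly as $G(n,p)$.
\end{lemma}

\begin{proof}
For each $i$ and each $a\in\Gamma_i$, choose $U^0(a)\in\{0,\dots,2^s-1\}$ uniformly and independently, and let $U^1(a)=(U^0(a)+W_i(a))\bmod 2^s$. For $b\in\{0,1\}$ and $0\le j<s$, let $X^b_{i,j}$ be the set of $a\in\Gamma_i$ for which the $j$th binary digit of $U^b(a)$ is $1$. Then $W_i\equiv\sum_j2^j(X^1_{i,j}-X^0_{i,j})\pmod{2^s}$. By linearity,
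\begin{equation}\label{eq:expand}
f^*(W_1,\dots,W_k)\equiv\sum_{j_1,\dots,j_k}2^{j_1+\dots+j_k}\,
f^*\big(X^1_{1,j_1}-X^0_{1,j_1},\dots,X^1_{k,j_k}-X^0_{k,j_k}\big)\pmod{2^s}.
\end{equation}

Let $Y$ contain each pair outside $\bigcup_iP_i$ independently with probability $p$. For $\mathbf j=(j_1,\dots,j_k)$ and $\mathbf b\in\{0,1\}^k$, put $G_{\mathbf j,\mathbf b}=Y\cup\bigcup_iX^{b_i}_{i,j_i}$. In the sum
$$\sum_{\mathbf b}(-1)^{k-b_1-\dots-b_k}f(G_{\mathbf j,\mathbf b}),$$
a term of $f$ with no variable from some $P_i$ cancels, because its value does not depend on $b_i$. So this sum equals the value of $f^*$ indexed by $\mathbf j$ in \eqref{eq:expand}.

Finally, fix $\mathbf j$ and $\mathbf b$, and condition on all the sets $\Gamma_i$ and $W_i$. The numbers $U^{b_i}(a)$, over all $i$ and $a\in\Gamma_i$, are uniform and independent. Hence $G_{\mathbf j,\mathbf b}$ contains each pair of $\bigcup_i\Gamma_i$ independently with probability $1/2$, whatever the $W_i$ are. Removing the conditioning, we get $G_{\mathbf j,\mathbf b}\sim G(n,p)$.
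\end{proof}

\begin{lemma}\label{lem:extract}
Let $H$ have $k$ edges, let $J$ be a folding of $H$, and let $n=v(H)N$. Let $W$ be a subhost of $\Gamma\sim\Gamma_J(N,2p)$, chosen in any way. Then $\col(J,W)$ modulo $2^s$ can be computed from the values of $\inj(H,\cdot)$ on $O(s^k)$ graphs, each distributed as $G(n,p)$. If $H=J=C_k$, the number of closed $k$-walks may be used in place of $\inj(H,\cdot)$.
\end{lemma}

\begin{proof}
Identify the classes $V_i$ with disjoint subsets of $[n]$, and for $e=ij\in E(J)$ let $P_e$ be the set of pairs between $V_i$ and $V_j$. We will apply Lemma~\ref{lem:self} to these $k$ sets.

Suppose first that $J=C_k$ and that $f$ counts closed $k$-walks. A closed $k$-walk with an edge in every $P_e$ goes around the classes once. Hence $f^*(W)=2k\cdot\col(J,W)$, and it suffices to compute $f^*(W)$ modulo $2^{s+O(1)}$.

Now let $f=\inj(H,\cdot)$. We use induction on $v(H)-v(J)$. The value $f^*(W)$ counts the injective homomorphisms from $H$ to the graph $\bigcup_eW_e$ which use one edge from each $W_e$. Recording the class of each image turns such a map into a homomorphism $\varphi:H\to J$ which is bijective on edges. Fix $\varphi$, and let $\ker\varphi$ be the partition of $V(H)$ into its fibres.

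Let $\pi$ be a partition refining $\ker\varphi$. Then $\varphi$ induces a homomorphism $\psi:H/\pi\to J$. No two edges of $H$ are merged in $H/\pi$, so $H/\pi$ is a folding of $H$ and $\psi$ is bijective on edges. Let $W^{\varphi,\pi}$ be the $(H/\pi)$-host in which the class of a vertex $u$ is a copy of $V_{\psi(u)}$, and the relation of an edge $e$ is a copy of $W_{\psi(e)}$. Thus $\col(H/\pi,W^{\varphi,\pi})$ counts the homomorphisms from $H$ to $\bigcup_eW_e$ which send each $v$ into $V_{\varphi(v)}$ and are constant on the blocks of $\pi$. M\"obius inversion in the partition lattice gives
\begin{equation}\label{eq:mobius}
f^*(W)=\sum_\varphi\ \sum_{\pi\text{ refines }\ker\varphi}\mu(\pi)\,\col(H/\pi,W^{\varphi,\pi}),
\qquad \mu(\pi)=\prod_{S\in\pi}(-1)^{|S|-1}(|S|-1)!\,.
\end{equation}

The terms with $\pi=\ker\varphi$ add up to $\lambda\cdot\col(J,W)$, where $\lambda=\sum_\varphi\mu(\ker\varphi)$. There is at least one $\varphi$, and every summand has sign $(-1)^{v(H)-v(J)}$, so $\lambda\ne0$.

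In each of the remaining terms, $H/\pi$ has more vertices than $J$. (There are no such terms if $v(J)=v(H)$.) Define $\Gamma^{\varphi,\pi}$ from $\Gamma$ in the same way as $W^{\varphi,\pi}$ was defined from $W$. Since $\psi$ is injective on edges, no relation of $\Gamma$ is copied twice, and so $\Gamma^{\varphi,\pi}\sim\Gamma_{H/\pi}(N,2p)$. The induction hypothesis therefore applies to its subhost $W^{\varphi,\pi}$.

Let $2^a$ be the largest power of $2$ dividing $\lambda$. We compute $f^*(W)$ and all the remaining terms modulo $2^{s+a}$. By \eqref{eq:mobius} this gives $\lambda\cdot\col(J,W)$ modulo $2^{s+a}$, and hence $\col(J,W)$ modulo $2^s$.
\end{proof}

The next lemma is all that we need from this section.

\begin{lemma}\label{lem:oracle}
For every $H$ there is an $\eps_H>0$ with the following property. Let $J$, $n$, $\Gamma$ and $W$ be as in Lemma~\ref{lem:extract}. Suppose that the copies of $H$ in $G(n,p)$ (or the closed $k$-walks, if $H=J=C_k$) can be counted in time $O(n^c)$, where $c\ge2-\alpha$.
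\begin{enumerate}
\item If the error is small, then $\col(J,W)$ can be computed in time $\tilde O(n^c)$ with error $o(1)$.
\item If the error is at most $\eps_H$, then one can decide whether $\col(J,W)>0$ in time $\tilde O(n^c)$ with error at most $1/4$.
\end{enumerate}
The probabilities are taken over $\Gamma$, $W$ and the coins of the algorithm.
\end{lemma}

\begin{proof}
For Item 1, apply Lemma~\ref{lem:extract} with $s=O(\log n)$ such that $2^s>N^{v(J)}$. There are $O(\log^kn)$ queries, each of which is constructed in time $\tilde O(n^{2-\alpha})$. By the union bound, all are answered correctly with probability $1-o(1)$.

For Item 2, let $W'$ keep each pair of $W$ independently with probability $1/2$. Then $\col(J,W')$ is a multilinear polynomial of degree $k$ in the random bits, with a different monomial for each tuple counted by $\col(J,W)$. A non-zero multilinear polynomial of degree $k$ over $\mathbb F_2$ equals $1$ on at least a $2^{-k}$ fraction of its inputs. So if $\col(J,W)>0$, then $\col(J,W')$ is odd with probability at least $2^{-k}$. We sample $2^{k+2}$ independent subhosts $W'$, apply Lemma~\ref{lem:extract} with $s=1$ to each, and accept if some count is odd. The total number of queries is bounded by a constant $Q$ depending only on $H$. With $\eps_H=1/(10Q)$, the error is at most $e^{-4}+1/10+o(1)<1/4$.
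\end{proof}

\section{Counting Arbitrary Patterns: Embedding by Blocks}\label{sec:labels}

Our first embedding represents each vertex of the worst-case host by a block of vertices of $\Gamma$.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $B$ be an $H$-host with classes of size at most $M$. Put $N=\lceil M^{1/\gamma}\rceil$ and $n=v(H)N$, and sample $\Gamma\sim\Gamma_H(N,2p)$. In each class $V_i$ fix disjoint blocks $V_{i,x}$, one for each $x\in B_i$, of size $N'=\lfloor N/M\rfloor=\Omega(n^{1-\gamma})$. For $e=ij$ define
$$W_e=\Gamma_e\cap\bigcup_{(x,y)\in B_e}V_{i,x}\times V_{j,y}.$$
Replacing vertices by their blocks maps a tuple counted by $\col(H,W)$ to a tuple counted by $\col(H,B)$. So if $\col(H,B)=0$, then $\col(H,W)=0$.

Conversely, suppose that $(x_i)$ is counted by $\col(H,B)$. On the blocks $V_{i,x_i}$ the host $W$ agrees with $\Gamma$, so there it is distributed as $\Gamma_H(N',2p)$. For every non-empty $K\subseteq E(H)$ we have $|K|\le\rho(H)u(K)$, and hence
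$$(N')^{u(K)}(2p)^{|K|}\ge\big(N'p^{\rho(H)}\big)^{u(K)}=\Omega\big(n^{1-\gamma-\alpha\rho(H)}\big).$$
This tends to infinity, so Lemma~\ref{lem:moment} with $R=\emptyset$ gives $\col(H,W)>0$ with probability $1-o(1)$. Item 2 of Lemma~\ref{lem:oracle}, with $J=H$, now decides whether $\col(H,B)>0$ in time $\tilde O(n^c)=\tilde O(M^{c/\gamma})$, with error at most $1/4+o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clique}]
Detecting a $k$-clique in a graph is the instance of $\textsc{detect}_{K_k}$ in which every class is a copy of the vertex set and every relation is the adjacency relation. Hence $w_k\le c/\gamma$ for every $0<\gamma<1-\alpha(k-1)/2$.
\end{proof}

\section{Counting Cycles: Embedding by Trees}\label{sec:trees}

Theorem~\ref{thm:general} is of little use for a cycle, since $\textsc{detect}_{C_k}$ is easy. Instead we fold the cycle into a subdivision of a hard pattern. We represent each vertex of the worst-case host by trees which are so large that any two of them are joined by an edge.

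\begin{lemma}\label{lem:trees}
Let $h=\lceil1/(1-\alpha)\rceil$, and let $J$ be obtained from a loopless multigraph $F$ by replacing every edge with a path of length at least $2h+1$. Let $B$ be an $F$-host with classes of size at most $M=N^{1/3}$, where $N=\Theta(n)$. Given $\Gamma\sim\Gamma_J(N,2p)$, one can find in time $\tilde O(n^2)$, with probability $1-o(1)$, a subhost $W$ with $\col(J,W)=\col(F,B)$.
\end{lemma}

\begin{proof}
For $i\in V(F)$, identify $B_i$ with a subset of $V_i$. Fix an edge $e=ij$ of $F$. The classes along the corresponding path of $J$ can be listed as
$$V_i=L_0,\ L_1,\ \dots,\ L_a,\ L'_{a'},\ \dots,\ L'_1,\ L'_0=V_j,\qquad a,a'\ge h.$$
We will choose $W$ on these layers so that the number of paths from $x\in V_i$ to $y\in V_j$ with one vertex in each layer is $1$ if $(x,y)\in B_e$, and $0$ otherwise. Doing this for every $e$ proves the lemma.

Put $D=N^{3/(5a)}$ and $q=D/N$. Since $a\ge1/(1-\alpha)$, we have $q\le2p$. By discarding pairs at random, we may assume that the pairs between consecutive layers among $L_0,\dots,L_a$ are present independently with probability $q$.

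For $l=0,\dots,a$ we construct disjoint sets $T_l(x)\subseteq L_l$, one for each $x\in B_i$, of size $s_l=\lceil(D/4)^l\rceil$. Start with $T_0(x)=\{x\}$. Given the sets in layer $l<a$, call $v\in L_{l+1}$ a \emph{candidate} for $x$ if $v$ has exactly one neighbour in $\bigcup_{x'}T_l(x')$, and this neighbour lies in $T_l(x)$. We call this neighbour the \emph{parent} of $v$. Note that
$$Ms_lq=O\big(N^{1/3}D^{a}/N\big)=O(N^{-1/15}).$$
So each $v$ is a candidate for $x$ with probability at least $s_lq(1-q)^{Ms_l}=(1-o(1))s_lq$, independently of the other vertices of $L_{l+1}$. By Chernoff's inequality, $x$ has at least $Ds_l/2\ge s_{l+1}$ candidates, except with probability $e^{-\Omega(D)}$. Let $T_{l+1}(x)$ consist of $s_{l+1}$ of them, and add to $W$ the pairs joining these vertices to their parents. No vertex is a candidate for two different $x$, so the new sets are disjoint. By the union bound the construction succeeds with probability $1-o(1)$, and it gives $|T_a(x)|=\Omega(N^{3/5})$.

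In the same way, starting from $V_j$, we construct disjoint sets $T'_{a'}(y)\subseteq L'_{a'}$ of size $\Omega(N^{3/5})$ for $y\in B_j$. The pairs between $L_a$ and $L'_{a'}$ have not been examined so far. For given $x$ and $y$, the probability that $\Gamma$ has no pair between $T_a(x)$ and $T'_{a'}(y)$ is at most $\exp(-\Omega(pN^{6/5}))\le\exp(-\Omega(N^{1/5}))$. So with high probability there is such a pair for all $x$ and $y$. We add exactly one of them to $W$ for each $(x,y)\in B_e$.

A path in $W$ through all the layers uses one of these middle pairs, and the rest of it is obtained by following parents on both sides. Hence these paths correspond bijectively to the pairs of $B_e$, with the correct endpoints.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}, Part (i)]
Let $B$ be an $F$-host, where $1\le e(F)\le t/20$. Add fewer than $e(F)$ edges to make $F$ connected, and give them complete relations. Then double every edge, giving both copies the same relation. Neither step changes the count. The new multigraph is connected, has even degrees, and has at most $4e(F)\le(1-\alpha)k/5$ edges.

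Since $2h+1\le5/(1-\alpha)$, we can replace its edges by paths of length at least $2h+1$ so that the resulting simple graph $J$ has exactly $k$ edges. This graph is connected and has even degrees, so it is a folding of $H$. Take $N=M^3$ and $n=v(H)N$, and apply Lemma~\ref{lem:trees} followed by Lemma~\ref{lem:oracle}. The running time is $\tilde O(n^c)=\tilde O(M^{3c})$.
\end{proof}

For the converse we observe that the only quotients of $H$ which occur in $G(n,p)$ are close to being forests.

\begin{proof}[Proof of Theorem~\ref{thm:cycles}, Part (ii)]
Let $G\sim G(n,p)$, and let $\mathcal S$ be the set of quotients $J$ of $H$ with $\alpha\rho(J)\le1$. Note that $H\in\mathcal S$. A quotient outside $\mathcal S$ has a subgraph $K$ with $v(K)<\alpha e(K)$, so it appears in $G$ with probability at most $n^{v(K)-\alpha e(K)}=n^{-\Omega(1)}$. Assume that no such quotient appears. Then for every $J\in\mathcal S$,
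$$\hom(J,G)=\sum_{\pi:\ J/\pi\in\mathcal S}\inj(J/\pi,G).$$
When $\mathcal S$ is ordered by the number of vertices, this system is triangular with unit diagonal. So $\inj(H,G)$ is a fixed linear combination of the numbers $\hom(J,G)$ with $J\in\mathcal S$. Each of these is a product over the components of $J$.

Let $J_0$ be such a component. Then $e(J_0)-v(J_0)\le(1-\alpha)e(J_0)\le t$. View $\hom(J_0,G)$ as a sum, over all maps $V(J_0)\to[n]$, of a product of weights: every edge carries the adjacency matrix of $G$, and every vertex carries the all-ones vector. As long as more than one vertex remains, apply one of the following steps if possible:
\begin{itemize}
\item absorb a loop into the weight of its vertex;
\item sum out a vertex of degree $1$, absorbing the result into the weight of its neighbour;
\item sum out a loopless vertex of degree $2$, replacing its two edges by one edge (possibly a loop) which carries the corresponding matrix product.
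\end{itemize}
Each step takes time $\tilde O(n^3)$, preserves the sum and connectivity, and does not increase the number of edges minus the number of vertices.

If a single vertex remains, we add up its weights. Otherwise we are left with a loopless multigraph $F$ of minimum degree at least $3$. Then $v(F)\le2e(F)/3$, and so $e(F)\le3(e(F)-v(F))\le3t$. Absorb each vertex weight into an incident edge. All weights are non-negative integers bounded by $n^{O(1)}$. Writing them in binary and expanding the product expresses the sum as a combination of $(\log n)^{O(1)}$ values $\col(F,B)$, with classes of size $n$. We compute each value by running the assumed algorithm $O(\log n)$ times and taking the majority. The total time is $\tilde O(n^c)$ and the error is $n^{-\Omega(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
Suppose that the matching with $j$ edges is not in $\mathcal H$, and let $H\in\mathcal H$. If $\alpha\rho(H)>1$, then the answer $0$ has error $n^{-\Omega(1)}$. Otherwise take a maximum matching of $H$, with $\nu$ edges. Its vertices span at most $2\nu/\alpha$ edges. Join two matching edges if some edge of $H$ connects them. The resulting graph has average degree at most $4/\alpha$, so by Tur\'an's theorem $H$ has an induced matching with at least $\nu/(1+4/\alpha)$ edges. Hence $\nu<j(1+4/\alpha)$, and $H$ has a vertex cover whose size is bounded in terms of $j$ and $\alpha$. Copies of such graphs can be counted with a bounded exponent, even in the worst case (see \cite{CM}).

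Now suppose that $\mathcal H$ contains all matchings. If $\mathcal H$ is $\alpha$-tractable, then Part (i) of Theorem~\ref{thm:cycles}, applied to a large enough matching, solves $\textsc{count}_{K_k}$ with an exponent independent of $k$. Conversely, $\inj(H,G)$ is the number of $v(H)$-cliques in the graph on $V(H)\times V(G)$ in which $(u,x)$ and $(u',x')$ are adjacent if $u\ne u'$, $x\ne x'$, and either $uu'\notin E(H)$ or $xx'\in E(G)$. So a bounded exponent for cliques gives one for all patterns, and repetition makes the error small.
\end{proof}

\section{Counting Closed Walks: Embedding by Routing}\label{sec:routing}

To avoid any loss in the exponent, we must embed a host with nearly $n$ vertices, and then there is no room for disjoint large trees. We give every pair of the host its own path instead.

Fix an integer $r\ge3$ such that $\delta=1/(2r-2)$ satisfies $2\delta<1-\alpha$. Let $g\in\{r,r+1\}$, and let $L_0,\dots,L_g$ be layers of size $N=\Theta(n)$, with each pair between consecutive layers present independently with probability $2p$. A \emph{route} is a path with one vertex in each layer.

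\begin{lemma}\label{lem:routing}
Let $S\subseteq L_0\times L_g$ be a set of at most $N^{1-\delta}$ pairs, chosen independently of the graph, such that every vertex lies in at most $N^\delta$ of them. With probability $1-o(1)$, one can find internally disjoint routes, one joining each pair of $S$, in time $\tilde O(n^{2-\alpha}+N^{3/2+2\delta})$.
\end{lemma}

\begin{proof}
Put $D=N^{2\delta}$ and $q=D/N\le2p$. By discarding pairs at random we may assume that the edge probability is $q$. In each inner layer choose $z=2/\delta$ disjoint parts of size $N'=\lfloor N/z\rfloor$. We make $z$ independent attempts, the $i$th of which uses only $L_0$, $L_g$ and the $i$th part of every inner layer. Within one attempt, the expected number of routes joining two given vertices is $\beta=(N')^{g-1}q^g=\Theta(D^g/N)$. Since $D^{r-1}=N$, we have $\beta=\Omega(D)$.

An attempt goes as follows. If some vertex has more than $2D$ neighbours in an adjacent layer, we abandon it; this has probability $Ne^{-\Omega(D)}$. Otherwise, for every pair of $S$ which is joined by at least $\beta/2$ routes, we pick one of them uniformly at random, independently of the other pairs. A picked route is \emph{clean} if it shares no inner vertex with another picked route. We claim that each fixed $(x,y)\in S$ receives a clean route with probability $1-O(N^{-\delta})$.

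First apply Lemma~\ref{lem:moment} to the path of length $g$, with $R$ consisting of its two ends. If $K$ omits an edge of the path, then $u(K)\ge|K|$, as we see by mapping each edge of $K$ to its endpoint nearer to the omitted edge. If $K$ is the whole path, then $(N')^{u(K)}q^{|K|}=\beta$. So $\Lambda=\Omega(D)$, and a route $P$ is picked for $(x,y)$ with probability $1-O(1/D)$.

Next we bound the probability of a collision. The distribution of the graph is invariant under permutations of $L_0$ and of $L_g$. For the analysis we may therefore move the endpoints of the pairs in $S$ by independent uniform permutations of these two layers. Condition on the graph, on the positions of $x$ and $y$, and on $P$. Let $v$ be an inner vertex of $P$, and let $(x',y')$ be another pair of $S$.
\begin{itemize}
\item Suppose that $x'\ne x$ and $y'\ne y$. The position of $(x',y')$ is uniform among $(N-1)^2$ possibilities, so any given route is picked for it with probability at most $2/(\beta(N-1)^2)$. At most $(2D)^g$ routes contain $v$. Hence the route of $(x',y')$ contains $v$ with probability $O(1/N)$.
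\item Suppose that $x'=x$; the case $y'=y$ is symmetric. Any given route starting at $x$ is picked for $(x',y')$ with probability at most $2/(\beta(N-1))$. At most $(2D)^{g-1}$ routes contain both $x$ and $v$. Hence the route of $(x',y')$ contains $v$ with probability $O(1/D)$.
\end{itemize}
Summing over $v$ and $(x',y')$, we find that $P$ fails to be clean with probability $O(N^{1-\delta}/N+N^\delta/D)=O(N^{-\delta})$. This proves the claim.

The probability that some pair fails in all attempts is therefore $O(N\cdot N^{-\delta z})=O(1/N)$. We keep one clean route for each pair. Routes from different attempts have no inner vertex in common, so the routes we keep are internally disjoint.

To count and sample the routes joining $x$ and $y$, list the paths from $x$ to $L_{\lceil g/2\rceil}$ and those from $y$ to the same layer, and group them by their last vertex. This takes time $\tilde O(D^{(r+2)/2})=\tilde O(N^{1/2+3\delta})$ for each of the at most $N^{1-\delta}$ pairs.
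\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walks}]
Choose $r$ so large that $2\delta<1-\alpha$, $3/2+2\delta\le c$ and $c/(1-\delta)<c+\eps$. Discard the isolated vertices of the given digraph. Its number of closed $\ell$-walks is $\col(C_\ell,B)$, where each class of $B$ is a copy of the vertex set, and each relation is a copy of the edge set, directed along the cycle. By color-coding \cite{AYZ}, detecting a directed $\ell$-cycle reduces to a constant number of instances in which the classes form a random partition of the vertex set. So it suffices to compute $\col(C_\ell,B)$ when all classes and relations have size at most $2m$. Put $N=\lceil(2m)^{1/(1-\delta)}\rceil$.

We first reduce the degrees. Let $S\subseteq X\times Y$ be one of the relations, and let $h=2/\delta$. For large $m$ we can give the pairs of $S$ distinct names, which are strings of length $h$ over an alphabet of size $\lfloor N^\delta\rfloor$. For $1\le i<h$, let $X_i$ be the set of all $(x,\sigma)$ such that $\sigma$ is the length-$i$ prefix of the name of some pair $(x,y)\in S$. Define $Y_i$ in the same way. Replace $S$ by the chain of classes
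$$X,\ X_1,\ \dots,\ X_{h-1},\ S,\ Y_{h-1},\ \dots,\ Y_1,\ Y,$$
in which each element is related to its truncation in the next class towards $X$ or $Y$. An element of $S$ is related to its truncations on both sides. Paths through this chain correspond bijectively to the pairs of $S$, with the correct endpoints. All the new classes and relations have size at most $2m\le N^{1-\delta}$, and all degrees in these relations are at most $N^\delta$. By inserting identity relations as well, we obtain for every $\ell'\ge2h\ell$ a $C_{\ell'}$-host $B'$ which obeys these bounds and has $\col(C_{\ell'},B')=\col(C_\ell,B)$.

Now take $k\ge r\cdot\max\{2h\ell,r\}$ for which the assumed algorithm exists, and let $\ell'=\lfloor k/r\rfloor$. Since $\ell'\ge r$, the number $k$ is a sum of $\ell'$ numbers from $\{r,r+1\}$. So $C_k$ is obtained from $C_{\ell'}$ by replacing each edge with a path of length $r$ or $r+1$. Let $n=kN$, sample $\Gamma\sim\Gamma_{C_k}(N,2p)$, and identify the classes of $B'$ with subsets of the corresponding classes of $\Gamma$. Apply Lemma~\ref{lem:routing} to each relation of $B'$, and let $W$ be the union of all the routes. As the routes are internally disjoint, $\col(C_k,W)=\col(C_{\ell'},B')$. Item 1 of Lemma~\ref{lem:oracle} computes this number, and the total time is $\tilde O(n^c)=O(m^{c+\eps})$.
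\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:moment}}

Let $u=v(J)-|R|$, so that $\mathbb EX=(N')^uq^{e(J)}$. Write $X$ as a sum of indicator variables, one for each tuple. Given two tuples, let $K$ be the set of edges of $J$ on both of whose endpoints they agree. If $K=\emptyset$, the two indicators are independent. For a fixed $K\ne\emptyset$ there are at most $(N')^{2u-u(K)}$ such pairs of tuples, and for each of them both indicators equal $1$ with probability $q^{2e(J)-|K|}$. Hence
$$\mathrm{Var}(X)\le\sum_{K\ne\emptyset}(N')^{2u-u(K)}q^{2e(J)-|K|}\le 2^{e(J)}\,\frac{(\mathbb EX)^2}{\Lambda},$$
and the lemma follows from Chebyshev's inequality. \qed

\end{document}
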